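\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\begin{document}
\title[An Alexandrov theorem]{An Alexandrov theorem in Heisenberg groups of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all sufficiently large $n$, a closed, connected, embedded hypersurface of constant $p$-mean curvature in the Heisenberg group $H_n$ is a Pansu sphere. No umbilicity, symmetry or stability is assumed. The proof rests on a sharp inequality of Heintze--Karcher type. For every $n\ge2$, we also remove the hypothesis on the Euler number from the classification of closed umbilic hypersurfaces of constant sigma-$i$ curvature.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

In \cite{CCHY1,CCHY2}, Cheng, Chiu, Hwang and Yang characterized Pansu spheres among the umbilic hypersurfaces of $H_n$, $n\ge2$. Theorem A of \cite{CCHY2} says that an immersed, connected, orientable, closed, umbilic hypersurface with nonvanishing Euler number and positive constant sigma-$i$ curvature is a Pansu sphere. Umbilicity reduces the question to an ODE. The Alexandrov problem asks whether, for $i=1$ and embedded hypersurfaces, it can be dropped. We answer this for all large $n$.

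We first fix notation. The contact structure of $H_n=\mathbb C^n\times\mathbb R$ is $\xi=\ker(dt+\sum(x_jdy_j-y_jdx_j))$. It carries the complex structure $J$ and the Levi metric, written as a dot. Put $T=\partial_t$, and let $\nabla$ be the connection for which left invariant fields are parallel. A point of a hypersurface $\Sigma$ is singular if $T\Sigma=\xi$ there, and regular otherwise. As in \cite{CCHY2}, hypersurfaces are $C^2$, and smooth on the regular part.

At a regular point let $\nu$ be the horizontal unit normal, pointing outward if $\Sigma$ bounds a domain. Put $e=J\nu$, and define $\alpha$ by requiring that $Z=T-\alpha\nu$ be tangent. Write $\xi\cap T\Sigma=\mathbb Re\oplus\xi'$ orthogonally, and let $J'=J$ on $\xi'$, $J'e=0$. The shape operator
\[
SX=\nabla_X\nu+\alpha J'X,\qquad X\in\xi\cap T\Sigma,
\]
is symmetric. Its $i$-th elementary symmetric function is the sigma-$i$ curvature $\sigma_{i,n}$, and $H=\sigma_{1,n}$ is the $p$-mean curvature. We call $\Sigma$ umbilic if $S=kI$ on $\xi'$; then $Se=le$. The $p$-area is $dP=|n_\xi|\,dA$, where $n_\xi$ is the horizontal part of the unit normal for the Riemannian metric in which $T$ is a unit vector orthogonal to $\xi$. The Pansu spheres are the dilates of
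\[
2|t|=|z|\sqrt{1-|z|^2}+\arccos|z|,\qquad |z|\le1.
\]
This sphere has $k=1$, $l=2$ and $H=2n$.

\medskip
\textbf{Theorem A.} \emph{There is an integer $n_0$ with the following property. If $n\ge n_0$, every closed, connected, embedded hypersurface of $H_n$ with constant $p$-mean curvature is a Pansu sphere up to a Heisenberg translation.}
\medskip

We deduce this from an inequality. Put $w=1+\alpha\arctan\alpha$. Let $\Phi(y)=y-y^2/4$ for $y\le2$ and $\Phi(y)=1$ for $y\ge2$.

\medskip
\textbf{Theorem B.} \emph{Let $n\ge n_0$. Let $\Omega\subset H_n$ be a bounded domain with $C^2$ boundary $\Sigma$, and suppose $H\ge2n-1$ at the regular points. Then}
\begin{equation}\label{HK}
2n(2n+2)|\Omega|\le\int_\Sigma\Big(2n+1-\Phi\big(w\,(H-2n)\big)\Big)\,dP .
\end{equation}
\emph{By dilation, $H\ge H_0>0$ implies $(2n+2)H_0|\Omega|\le(2n+1)P(\Sigma)$. Pansu spheres give equality in this bound.}
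\medskip

For umbilic hypersurfaces we have the following in every dimension.

\medskip
\textbf{Theorem C.} \emph{Let $n\ge2$ and $1\le i\le2n-1$. An immersed, connected, orientable, closed, umbilic hypersurface of $H_n$ on which $\sigma_{i,n}$ is a positive constant is a Pansu sphere up to a Heisenberg translation.}
\medskip

Ritor\'e and Rosales proved the Alexandrov theorem for area-stationary surfaces in $H_1$ \cite{RR2}. For $n\ge2$ it was known for rotationally invariant or umbilic hypersurfaces \cite{RR1,CCHY1,CLL}. Chen, Kao and Lien recently proved it for volume-preserving stable hypersurfaces \cite{CKL1}, and they solved the isoperimetric problem \cite{CKL2}. The function $w$, which is the normal speed of a dilating Pansu sphere, is their test function. The last step of our proof of Theorem A is a form of their Hessian identity.

Our scheme follows Reilly \cite{Re} and Ros \cite{Ros}: we solve a Dirichlet problem and integrate a divergence inequality. The Euclidean inequality cannot simply be copied, since already in $H_1$ the Pansu sphere does not minimize the usual Heintze--Karcher quotient \cite{FPV}. We use instead weights that depend on $\alpha$ and on a length scale which decreases along the level sets.

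Theorem A falls short of the full conjecture. The constant $n_0$ given by the proof is very large, and we have not computed it. The dimensions $2\le n<n_0$ remain open, as does the removal of umbilicity for $i\ge2$.

Section 2 collects identities on a hypersurface. Section 3 proves the divergence inequality. Theorem B is proved in Section 4, and Theorems A and C in Section 5.

\section{Identities on a hypersurface}

Put $N=2n$, $m=N-2$, $s=1+\alpha^2$ and $\theta=\arctan\alpha$. For a function $g$, let $\nabla_bg$ be its horizontal gradient, and let $\nabla g$ and $\nabla'g$ be the parts in $\xi\cap T\Sigma$ and $\xi'$. We write $\Div$ for the ambient divergence and $\dv$ for the divergence on $\Sigma$ with respect to $dP$.

Write $Se=le+b$ with $b\in\xi'$. Write the compression of $S$ to $\xi'$ as $kI+S^\circ$ with $S^\circ$ traceless. Set
\begin{gather*}
\kappa=H/N,\qquad d=\kappa-k,\qquad \rho=e\alpha,\qquad E=\nabla\alpha+se,\qquad X=md\,e+b,\\
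Q=m(m+1)d^2+2|b|^2+|S^\circ|^2\ge|X|^2 .
\end{gather*}
Then $l=2\kappa+md$ and $|S|^2=(N+2)\kappa^2+2m\kappa d+Q$. The Jacobi operator is
\[
L=\dv\nabla+q,\qquad q=|S|^2+4\rho+(N+2)\alpha^2 .
\]
The next lemma consists of variation and Codazzi formulas; compare \cite{CCHY1,GPV,CKL1}.

\medskip
\textbf{Lemma 2.1.} \emph{Under a deformation with velocity $v\nu$ we have $\dot\alpha=-Zv$ and $\dot H=-Lv$. Moreover, on the regular part,}
\begin{gather}
\dv e=N\alpha,\qquad \dv Z=-\alpha H,\qquad L\alpha=ZH,\label{basic}\\
\dv(J\nabla'g)=m(Zg+k\,eg)-b\cdot\nabla'g,\label{J}\\
\dv(Jb)=m(\rho+\alpha^2+\kappa^2+m\kappa d)+Q',\qquad |Q'|\le Q.\label{I}
\end{gather}

\begin{proof}
Let $\Sigma$ be a level set of $f$, and put $v=1/|\nabla_bf|$. Then $\nu=v\nabla_bf$ and $\alpha=vTf$. By the coarea formula,
\begin{equation}\label{coarea}
\dv V=v\Div(V/v)\quad\text{for $V$ tangent to the level sets.}
\end{equation}
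Left invariant horizontal fields satisfy $[V_1,V_2]=-2(JV_1\cdot V_2)T$, and $T$ is central. Commuting two derivatives of $f$ gives
\[
\nabla_\nu\nu=-\frac{\nabla v}v-2\alpha e,\quad \nabla_Z\nu=\nabla\alpha+2\alpha^2e,\quad v\,\nu\alpha=-Zv,\quad \Div(J\nabla_bf)=N\,Tf .
\]
These give $\dot\alpha$, $\dv e$ and $\dv Z$. Differentiating $H=\Div\nu$, we get
\[
\nu H=\Div(\nabla_\nu\nu)-(|S|^2-m\alpha^2)-2(\rho-\alpha\,ev/v)=-Lv/v .
\]
By linearity the variation formulas hold for speeds of any sign. Since $T=Z+\alpha\nu$ generates isometries, $L\alpha=ZH$.

For \eqref{J}, normalize $f$ so that $v=1$ on $\Sigma$. Take the divergence of $J\nabla'g=J\nabla_bg-(\nu g)e+(eg)\nu$ and use $[e,\nu]=le+b+2Z$.

For \eqref{I}, apply \eqref{J} to the components of $\nu$ and pair the result with $e$. With $\{E_j\}$ an orthonormal basis of $\xi'$, this gives
\[
\dv(Jb)=m(\rho+2\alpha^2+kl)-|b|^2-\sum_j J\nabla_{E_j}\nu\cdot\nabla_{JE_j}\nu .
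\]
The sum equals $m(k^2+\alpha^2)+|S^\circ_+|^2-|S^\circ_-|^2$, where $S^\circ_+$ commutes and $S^\circ_-$ anticommutes with $J$. Finally, $kl-k^2=\kappa^2+m\kappa d-(m+1)d^2$.
\end{proof}

It follows that, for any function $G$,
\begin{equation}\label{B}
\dv\Big(\tfrac1mJ\nabla'G-G(Z+e)\Big)=(k-1)\,eG-\tfrac1mb\cdot\nabla'G+(H-N)\alpha G .
\end{equation}
We will also use the elementary relations
\begin{gather}
\sqrt s\le w\le\tfrac\pi2\sqrt s,\quad w''=\frac2{s^2},\quad w-\alpha w'=\frac1s,\quad \Big(\frac{\alpha w}s\Big)'=\frac{2w-1}{s^2},\label{w}\\
\frac{2|X||E|}{s^2}\le\frac23\frac{|X|^2}s+\frac32\frac{|E|^2}{s^2}.\label{CS}
\end{gather}

\textbf{Lemma 2.2.} \emph{Let $\Sigma$ be closed and $n\ge2$. The area of $\{|n_\xi|\le r\}$ is $O(r^n)$, uniformly in a $C^2$ neighborhood of $\Sigma$. Hence $1/|n_\xi|$ is uniformly integrable. Also $\int\dv V\,dP=0$ for every tangent field $V$ on the regular part that has length $O(1/|n_\xi|)$ and integrable divergence.}

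\begin{proof}
Near a singular point, $\Sigma$ is a graph $t=\tau(z)$ and $|n_\xi|$ is comparable to the length of $\nabla\tau+Jz$. The differential of this map has antisymmetric part $J$, so its kernel is isotropic and its rank is at least $n$. Thus $n$ of its components belong to a $C^1$ coordinate system, which gives the area bound. Cutting off $V$ by a function of $|n_\xi|/r$ produces an error $O(r^{n-1})$.
\end{proof}

Note that $\alpha$ and $S$ are $O(|n_\xi|^{-1})$, and $\nabla\alpha=O(|n_\xi|^{-2})$.

\section{A divergence inequality}

We introduce a variable $M>0$ which will measure the gradient of a function. The value $M=1$ corresponds to the foliation by concentric Pansu spheres. Put $u=\log M$ and $D=M\partial_M$.

The construction has small parameters $\delta,\varepsilon,M_0,R_0>0$. It also has three large absolute constants $Y_0,c_0,\Gamma_0$, chosen in this order, before $N$. In this section, constants implied by $\lesssim$, $\asymp$ and $O$ do not depend on $N$ or on the small parameters. Put
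\[
M_1=\frac1{4Y_0},\qquad M_2=10^{-10},\qquad M_3=10^5,\qquad \varphi=w+\varepsilon\sqrt s .
\]
Thus $M_0\ll M_1\ll M_2$. All functions chosen below are smooth.

\subsection*{The weights}
(a) \emph{The function $\mu(M,\alpha)$.} For $M\ge10^{-3}$ let $\mu=M\varphi$. For $M_2\le M\le10^{-3}$ let $\mu=M(\sqrt s+\lambda(\varphi-\sqrt s))$, where $\lambda(M)$ increases from $0$ to $1$ and $|D\lambda|+|D^2\lambda|\le\frac12$. For $M\le M_2$ let
\[
\mu=M\omega,\qquad \omega=\sqrt{1+\varrho(M)^2\alpha^2}.
\]
Here $\varrho=1$ for $M\ge M_2$, and $\gamma=D\log\varrho$ satisfies $0\le\gamma\le\frac12$ and $|D\gamma|\le\frac14$. We take $\gamma=\frac12$ on $[100M_0,M_2/100]$ and $\gamma=0$ on $(0,2M_0]$. Put $W=\mu-\alpha\mu_\alpha$.

(b) \emph{The function $p(M)$.} Let $p=4(M-1)^2$ on $[2M_1,M_3/2]$. On $(0,2M_1]$ require $8(1-M)\le-p'\le Y_0$, with $-p'=Y_0$ on $(0,M_1]$. Then $p\le5$ on $(0,1]$. Beyond $M_3/2$ let $p$ be nondecreasing, and constant on $[M_3,\infty)$.

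(c) \emph{The function $h(M)$.} Let $h=10$ on $(0,M_0]$ and $h=0$ on $[2M_0,1]$, with $-40\le Dh\le0$ and $|D^2h|\lesssim1$ in between. For $M\ge1$ let $h=-\Lambda/M$, where $\Lambda$ is convex, vanishes on $[1,10^3]$, and equals $c_0M\log(4M/M_3)$ on $[M_3/2,2M_3]$. Choose $c_0\ge48M_3+1+\max p$ so large that $(p+\Lambda)''\ge8$ on $[1,2M_3]$.

Put $B=\Lambda-M\Lambda'$. Then $B=-c_0M$ on $[M_3/2,2M_3]$ and $dB=-M\,d\Lambda'$. Continue $\Lambda$ with $\Lambda''>0$ in such a way that
\begin{equation}\label{tail}
N-\Lambda'=\frac N3\Big(\frac{6M_3}M\Big)^{1/2},\qquad B=-M(N-\Lambda')\qquad\text{for }M\ge6M_3 .
\end{equation}
The two conditions are compatible. They can be met for large $N$, because they only require the mean of $M$ over $[2M_3,6M_3]$ with respect to $d\Lambda'$ to have a certain value $3M_3+O(1/N)$.

(d) \emph{The function $v(M,\alpha)$.} Let $v=\mu_M/M$ for $M\le2M_3$ and $v=c_0\varphi/|B|$ for $M\ge M_3$. The two formulas agree on the overlap. In both, $v/\mu_M$ depends only on $M$.

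(e) \emph{Cutoff functions of $M$.} The functions $\chi,\vartheta,\chi_1$ take values in $[0,1]$.
\begin{itemize}
\item $\chi=1$ on $[\frac12,2]$, $\chi=0$ outside $(10^{-3},10^3)$, and $|D\chi|\le\frac13$.
\item $\vartheta=0$ for $M\le M_3$, and $\vartheta=1$ for $M\ge2M_3$.
\item $\chi_1=0$ for $M\le6M_3$, and $\chi_1=1$ for $M\ge24M_3$.
\item $\Gamma\ge0$ vanishes for $M\le M_1/2$, and $\Gamma=\Gamma_0(M-1)^2(1-\vartheta)$ for $M\ge M_1$.
\end{itemize}

For $M\le2M_3$, direct differentiation gives
\begin{equation}\label{size}
\begin{gathered}
\mu\asymp D\mu\asymp M\omega,\quad v\asymp\omega/M,\quad -Dv\ge v/4,\quad |D\mu_\alpha|\lesssim M,\\
M/\omega^2\le W\lesssim M\lesssim\varrho^2,\qquad \varrho^2W/\omega^2\le\mu_{\alpha\alpha}\le2\varrho^2W/\omega^2 .
\end{gathered}
\end{equation}
For instance, if $M\le M_2$ and $x=1-\omega^{-2}$, then $\mu_M=\omega(1+\gamma x)$ and $D\log\mu_M\le x(2-x)/2+|D\gamma|\le\frac34$. Also $M/\varrho^2\ge10^{-14}$ for $M\ge M_0$. For each $\alpha$, the function $v$ decreases from $\infty$ to $0$.

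Set $\psi=-(N+h)\mu+p-N-1$ and $H_*=-\psi_M/\mu_M$. Where $h'\ne0$ we have $\mu=M\mu_M$. Hence
\[
y:=H_*-N=(Mh)'-p'/\mu_M,\qquad Y:=y-h=Dh-p'/\mu_M .
\]
These are $O(1)$ for $M\le2M_3$. For $M\ge M_3$ we have $H_*=N-\Lambda'>0$ and $Y=B/M$. Finally, put
\begin{gather*}
\kappa_*=H_*/N,\qquad G=m\chi\,\alpha w/s,\qquad a=\chi/s+4\chi_1vW,\\
K=-c_0\int_0^\alpha\varphi\varphi''\,d\alpha .
\end{gather*}
By \eqref{w}, $w/s+\alpha\int_0^\alpha ww''\ge w$. Therefore
\begin{equation}\label{K}
vWY+\alpha K\le-c_0\varphi/2\qquad\text{for }M\ge M_3 .
\end{equation}

\subsection*{The vector field}
Choose $R(\tau)$ with $0\le R'\le1$, equal to $R_0$ for $\tau\le0$, equal to $\tau$ on $[2R_0,2]$, and constant for $\tau\ge3$. Let $f\le2$ be a smooth function. Where $\nabla_bf\ne0$, we use the geometry of its level sets, write $R=R(f)$, and define $M$ and $\beta$ by
\[
v(M,R\alpha)\,|\nabla_bf|=1,\qquad \beta=R^2\mu(M,R\alpha)H+R\,\psi(M,R\alpha)-\delta .
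\]
A Heisenberg dilation, with $f$ and $R$ scaled as lengths, reduces any given level to $R=1$. It preserves $M$ and $R'$ and replaces $\delta$ by $\delta/R$. \emph{We write all formulas at $R=1$ and transport them to the other levels by this dilation.} Put
\[
\eta=H-H_*,\qquad A=\mu\nu+\mu_\alpha Z+\frac{G}{Nv}\,e .
\]

\textbf{Proposition 3.1.} \emph{Let $N$ be larger than an absolute constant, let $\delta>0$, and let $\varepsilon,M_0,R_0$ be small enough. There is a field $\mathcal V$, equal to $\beta\nu$ plus a field tangent to the level sets, with $|\mathcal V|\le C_f|\nabla_bf|^{-2}$ on compact sets, such that}
\begin{equation}\label{main}
N(N+2)+\Div\mathcal V\le\eta\,(\Div A-\mathcal S).
\end{equation}
\emph{Here $\mathcal S$ is the function of $f$ and $df$ given by \eqref{source} below.}

\begin{proof}
\textbf{Step 1: the identity.} Let a dot denote the derivative along $v\nu$. By Lemma 2.1,
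\[
v\Div(\beta\nu)=\eta\mu_M\dot M-\beta_\alpha Zv-\mu Lv+R'\beta_R+vH\beta .
\]
Add the divergence of $V_0=\mu\nabla v-v\mu_\alpha\nabla\alpha+v\beta_\alpha Z$, and use \eqref{basic}. The terms in $\nabla\alpha\cdot\nabla M$ cancel because $v_\alpha\mu_M=v\mu_{\alpha M}$. In the factors $\beta$, $\beta_\alpha$ and $\beta_R$, substitute $H=H_*+\eta$. The coefficient of $\eta$ is then $\dot\mu+vH\mu+\dv(v\mu_\alpha Z)$. By \eqref{coarea} we obtain
\begin{align*}
v\Div(\beta\nu)+\dv V_0={}&\eta v\Div(\mu\nu+\mu_\alpha Z)+R'\Psi+vH(WY+p-N-1-\delta)\\
&+g(Z)-v\mu_{\alpha\alpha}|\nabla\alpha|^2-vWq+(Dv)(D\mu)|\nabla u|^2,
\end{align*}
where
\[
\Psi=(\mu+\alpha\mu_\alpha)Y+\mu H_*+p-N-1,\qquad g=v\,(Y\,d\mu_\alpha-\mu_\alpha\,dh).
\]

The one-form $g$ equals $dK$ for $M\ge M_3$. For $M\le2M_3$ it equals
\[
(Dh)\,v\mu_{\alpha\alpha}\,d\alpha-(p'/M)\,d\mu_\alpha,
\]
and $v\mu_{\alpha\alpha}$ is independent of $M$ on each interval where $Dh\neq0$. Write $\hat g=g-d(\vartheta K)=g_1\,d\alpha+g_2\,du$ and $g_3=Dg_1-\partial_\alpha g_2$. Then $\hat g=0$ for $M\ge2M_3$. For $M\le2M_3$, \eqref{size} gives
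\begin{equation}\label{g}
|g_1|+|g_3|\lesssim v\mu_{\alpha\alpha},\qquad |g_2|\lesssim1\lesssim v\sqrt{W\mu}.
\end{equation}

Now put $\mathcal V=\beta\nu+(V_0+V_1)/v$, where
\begin{align*}
V_1={}&-\tfrac1m(g_1J\nabla'\alpha+g_2J\nabla'u)-\vartheta KZ-(\chi+\Gamma)\theta e\\
&+\tfrac amJb+\tfrac1mJ\nabla'G-G(Z+e).
\end{align*}
The bound on $|\mathcal V|$ follows by inspection. By \eqref{basic}, \eqref{J} and \eqref{B},
\[
v\big(N(N+2)+\Div\mathcal V\big)=\eta v\Div A+\mathcal P,
\]
where
\begin{align*}
\mathcal P={}&R'\Psi+vN(N+2)+vH(WY+p-N-1-\delta)+\vartheta\alpha HK\\
&-v\mu_{\alpha\alpha}|\nabla\alpha|^2-vWq+(Dv)(D\mu)|\nabla u|^2\\
&-k\,\hat g(e)+\tfrac1m\big(\hat g(b)-g_3\nabla'u\cdot J\nabla'\alpha\big)\\
&-\dv\big((\chi+\Gamma)\theta e\big)+\tfrac1m\dv(aJb)+(\kappa_*-1-d)\,eG-\tfrac1mb\cdot\nabla'G+y\alpha G .
\end{align*}
Expand the two divergences by \eqref{basic} and \eqref{I}. Then $\mathcal P$ is a polynomial of degree two in $U=(\eta,d,b,S^\circ,E,\nabla u)$, with coefficients depending on $(M,\alpha)$. Its linear term in $\eta$ is $-v\mathcal S\eta$, where
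\begin{equation}\label{source}
\mathcal S=N+1+\delta-p-WY+\frac{2(N+2)\kappa_*W}N-\frac1v\Big(\vartheta\alpha K+\frac{sg_1+2a\kappa_*}N\Big).
\end{equation}
It remains to show that $\mathcal P_0:=\mathcal P+v\mathcal S\eta\le0$.

\medskip
\textbf{Step 2: the range $M\le2M_3$.} For the moment take $R'=1$ and $\delta=0$. Write $\mathcal P_0=F+\mathcal P_1+\mathcal P_2$ according to degree, and put
\[
\|U\|^2=vW(\eta^2/N+Q)+v\mu_{\alpha\alpha}|E|^2+v\mu|\nabla u|^2 .
\]

\emph{The quadratic part.} By \eqref{size} and \eqref{g},
\begin{align*}
\mathcal P_2={}&-vW(\eta^2/N+Q)-v\mu_{\alpha\alpha}|E|^2+(Dv)(D\mu)|\nabla u|^2\\
&-\tfrac1mX\cdot(G_\alpha E+DG\,\nabla u)+O(N^{-1/2})\|U\|^2 .
\end{align*}
On the support of $G$ we have $vW\ge w/s$, $v\mu_{\alpha\alpha}\ge2w/s^2$ and $-(Dv)(D\mu)\ge w^2$. By \eqref{w}, \eqref{CS} and $|D\chi|\le\frac13$,
\begin{equation}\label{cross}
\tfrac1m|X|\,\big|G_\alpha E+DG\,\nabla u\big|\le\frac56\frac{w|X|^2}s+\frac32\frac{w|E|^2}{s^2}+\frac16w^2|\nabla u|^2 .
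\end{equation}
Hence $\mathcal P_2\le-c\|U\|^2$ for large $N$, with $c>0$ absolute.

\emph{The linear part.} With $E_0=E\cdot e$,
\begin{align*}
\mathcal P_1={}&v(2s\mu_{\alpha\alpha}-4W)E_0-2m\kappa_*vWd-\kappa_*(g_1E_0+g_2\,eu)-sg_1d\\
&-\Gamma E_0/s-\theta D(\chi+\Gamma)\,eu+\chi m\kappa_*d/s+\tfrac yN(G_\alpha E_0+DG\,eu)+sG_\alpha d .
\end{align*}
From \eqref{size} we have $s\mu_{\alpha\alpha}\lesssim W$ and $W^2/\mu_{\alpha\alpha}\lesssim1+Ws$. The second line is supported in a fixed compact range of $M$. It follows that
\begin{equation}\label{lin}
\mathcal P_1+\mathcal P_2\lesssim v(1+Ws).
\end{equation}
For $M=1$ and $\varepsilon=0$ the linear part vanishes. Indeed, the coefficient of $E_0$ is zero, and that of $md/s$ is $-2w+1+(2w-1)$. For $\frac12\le M\le2$ we therefore get
\[
|\mathcal P_1|\lesssim|M-1|\sqrt\omega\,\|U\|+\varepsilon(|E_0|+m|d|).
\]
In this range $\|U\|^2\gtrsim\varepsilon(E_0^2/s+m^2d^2)$, so
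\begin{equation}\label{lin1}
\mathcal P_1+\mathcal P_2\lesssim(M-1)^2\omega+\varepsilon s .
\end{equation}

\emph{The constant part.} This is
\begin{align*}
F={}&\Psi+v\big[N(N+2)+H_*(WY+p-N-1)\big]+\vartheta\alpha H_*K\\
&-v\big[s^2\mu_{\alpha\alpha}+W\big((N+2)(\kappa_*^2+\alpha^2)-4s\big)\big]+\kappa_*sg_1\\
&+(\chi+\Gamma)(1-N\alpha\theta)+\chi(\kappa_*^2-1)/s+y(\alpha G-sG_\alpha/N).
\end{align*}
Thus $F=NF_0+O(v(1+Ws))$, where
\[
F_0=\mu-1+v(1+WY+p-y-Ws)+\vartheta\alpha K-(\chi+\Gamma)\alpha\theta+\chi y\alpha^2w/s .
\]
We distinguish three cases. In Cases 2 and 3 we show that $F_0\le-c\,v(1+Ws)$. By \eqref{lin}, this gives $\mathcal P_0\le0$ for large $N$.

\emph{Case 1: $\frac12\le M\le2$.} First let $\varepsilon=0$, so that $y=Y=-8(M-1)/w$. Then $F=0$ at $M=1$. Moreover, $\partial_MF$ at $M=1$ is $\partial_My$ times
\begin{multline*}
2w+\alpha w'+w\Big(\frac Ns-N-1\Big)-\frac{2(N+2)w}{Ns}+\frac{2w}s+\frac2{Ns}\\
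+\frac{m\alpha^2w}s-\frac{m(2w-1)}{Ns}=\alpha w'-w+\frac1s=0 .
\end{multline*}
If $\Gamma_0\ge16$, we also have
\[
F_0=\frac{(M-1)^2}M(5\alpha\theta-3)-\Gamma\alpha\theta\le-\frac{3(M-1)^2w}M .
\]
So $F-NF_0$ vanishes to second order at $M=1$. Its second derivative in $M$ is $O(\omega)$, and hence it is $O((M-1)^2\omega)$.

Restoring $\varepsilon$ changes $F$ by $-\varepsilon(N-1)\varphi\sqrt s$, which comes from its second line, and by terms bounded by $C_N\varepsilon\omega$. Together with \eqref{lin1}, this gives $\mathcal P_0\le C_N\varepsilon v$ for large $N$.

\emph{Case 2: $M\le M_1$.} Here $\mu/v\le M^2$, $WY\le MY_0\le\frac14$ and $p\le5$. So $F_0/v\le7-y-Ws$, and it suffices to show $y+Ws/2\ge8$. For $M\le M_0$ we have $y\ge10$. For $M\ge M_0$ we have
\[
y\ge-40+\frac{2Y_0}{3\omega},\qquad Ws\ge\frac M{\varrho^2}(\omega-1)\ge10^{-14}(\omega-1).
\]
The claim follows for all $\omega\ge1$ once $Y_0$ is large. This fixes $Y_0$.

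\emph{Case 3: $M\in[M_1,\frac12]\cup[2,2M_3]$.} We have $F_0=(1-\vartheta)F_0'+\vartheta F_0''$. Here $F_0'$ and $F_0''$ are obtained by putting $\vartheta=0$ and $\vartheta=1$, respectively, including in $\Gamma$.

At $\alpha=\varepsilon=0$, with $\Pi=p-Mh$,
\[
MF_0'=(M-1)^2-(M-1)\Pi'+\Pi .
\]
For $M\ge2M_1$ this is at most $-3(M-1)^2$, since $\Pi''\ge8$ and $\Pi(1)=\Pi'(1)=0$. For $M\le2M_1$ it is at most $6-8(1-M)^2<0$. By compactness, $F_0'\le-c$ for $|\alpha|\le\alpha_0$ and small $\varepsilon$, with $c,\alpha_0>0$ independent of $\Gamma_0$. For all $\alpha$,
\[
F_0'\le C\omega-vWs-\Gamma_0(M-1)^2\alpha\theta,
\]
with $C$ independent of $\Gamma_0$. Choose $\Gamma_0$ so that the right side is at most $-\omega-vWs$ for $|\alpha|\ge\alpha_0$.

The term $F_0''$ occurs only for $M_3\le M\le2M_3$, where $1+p-y\le5c_0$. By \eqref{K},
\[
F_0''\le\Big(2M_3+\frac{5c_0}{M_3}-\frac{c_0}2\Big)\varphi-vWs\le-\frac{c_0}4\varphi-vWs .
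\]
This completes Case 3.

We now restore $\delta$ and $R'$. At a level with scale $R\le2$, this adds $-(\delta/R)vH_*-(1-R')\Psi$ to $\mathcal P_0$. We have $H_*\ge N/2$ and $|\Psi|\lesssim Nv$, and $R'\ne1$ only if $R\le2R_0$. So $\mathcal P_0\le0$ when $\varepsilon$ and $R_0$ are small in terms of $N$ and $\delta$.

\medskip
\textbf{Step 3: the range $M\ge2M_3$.} Here $\hat g$, $G$, $\chi$ and $\Gamma$ vanish, and $W/s\le\mu_{\alpha\alpha}\le2W/s$. The terms $-vWq$ and $\frac am\dv(Jb)$ contribute to $\mathcal P_0$ the product of $-vW$ and
\[
(N+2-4\chi_1)\Big(\kappa_*^2+\frac{\eta^2}{N^2}+\alpha^2\Big)+(2-4\chi_1)m\kappa d+Q-\frac{4\chi_1Q'}m+4(1-\chi_1)\rho .
\]
For large $N$ this expression is at least $Q/4+8\alpha^2+4(1-\chi_1)\rho$. We complete the square in $\rho$ using half of $-v\mu_{\alpha\alpha}|\nabla\alpha|^2$, which leaves at most $8(1-\chi_1)vW$.

The term $\frac1m\nabla'a\cdot Jb$ occurs only for $M\ge6M_3$. There
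\[
(Dv)(D\mu)=-v\mu/2,\qquad |a_\alpha|\lesssim v\sqrt{W\mu_{\alpha\alpha}},\qquad |Da|\lesssim v\sqrt{W\mu}.
\]
So it is absorbed by the remaining squares for large $N$. Using \eqref{K}, we arrive at
\[
\mathcal P_0\le R'\Psi+v\big[N(N+2)-(N+1-p)H_*\big]+8(1-\chi_1)vW-\tfrac12c_0H_*\varphi .
\]
Each of the first three terms is at most $c_0H_*\varphi/8$:
\begin{itemize}
\item We have $\Psi\le\varphi(B+MH_*)$. This is at most $6M_3H_*\varphi$ for $M\le6M_3$, and it vanishes for $M\ge6M_3$ by \eqref{tail}.
\item For $M\le6M_3$, the bracket is at most $2N(1+p+\Lambda')$ and $H_*\ge N/3$. Also $|B|\ge48(1+p+\Lambda')$, since this holds at $2M_3$ and $d|B|=M\,d\Lambda'$. For $M\ge6M_3$, the bracket is at most $2N^2$ and $H_*|B|=\frac23M_3N^2$.
\item Where $\chi_1\ne1$ we have $8vW\le192\varphi$ and $H_*\ge N/6$.
\end{itemize}
Hence $\mathcal P_0\le0$.
\end{proof}

From now on, $n_0$ is such that Proposition 3.1 holds for $N=2n\ge2n_0$.

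\section{Proof of Theorem B}

In this section constants may depend on $N$ and on the small parameters.

\medskip
\textbf{Lemma 4.1.} \emph{Let $\Omega$ be a bounded smooth domain. The problem}
\begin{equation}\label{pde}
\Div A=\mathcal S\ \text{ in }\Omega,\qquad f=1\ \text{ on }\partial\Omega
\end{equation}
\emph{has a solution $f\in C^2(\overline\Omega)$. It satisfies $f<1$ in $\Omega$ and $df\ne0$ on $\partial\Omega$, and $\{\nabla_bf=0\}$ has measure zero. On $\partial\Omega$, $|df|$ is bounded uniformly for domains in a bounded region that satisfy a uniform exterior sphere condition.}

\begin{proof}
We regard $A=W\nu+\mu_\alpha T+\frac GNJ\nabla_bf$ and $\mathcal S$ as functions of $f$ and of the covector $\pi=df$. Their dependence on $f$ is smooth and is only through $R$.

\emph{Regularity.} For $|\alpha|\ge1$ put $r=1/|\alpha|$. Since $w/|\alpha|=\arctan|\alpha|+r$, each of $\mu/|\alpha|$, $v/|\alpha|$ and $G$ is a smooth function of $(M,r^2)$ plus $r^3$ times such a function. Also $W=\partial_r(\mu/|\alpha|)$. The map $x\mapsto|x|x$ is $C^{1,1}$, so $A$ extends as a $C^{1,1}$ map across the covectors with $\nabla_bf=0$, $Tf\ne0$. The function $\mathcal S$ is smooth in $(M,r)$, and hence Lipschitz there.

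For $M\le M_0$, the map $A=\nabla_bf+\varrho^2(Tf)T$ is linear. In that range $\mathcal S$ is the positive constant $N+1+\delta-p(0)$ plus $M$ times a Lipschitz function of $\pi/|\pi|$. So $A\in C^{1,1}_{\rm loc}$ and $\mathcal S\in C^{0,1}_{\rm loc}$ everywhere. For large $|\pi|$, \eqref{tail} shows that $A$ is homogeneous of degree two and $|\mathcal S|\le C|\pi|$.

\emph{Ellipticity.} Let a dot denote a variation of $\pi$. Then
\[
v^2\,\dot\pi(\dot A)=-(Dv)(D\mu)\dot u^2+v\mu_{\alpha\alpha}\dot\alpha^2+vW|\dot\nu|^2+\tfrac1N\dot G\,(\dot\nu\cdot e).
\]
The computation in \eqref{cross} absorbs the last term. On compact ranges of $M$ we have $W\ge cs^{-1/2}$ and $\mu_{\alpha\alpha}\ge cs^{-3/2}$, because $\varepsilon>0$. So the right side is at least
\[
cs\,\big(\dot u^2+\dot\alpha^2/s^2+|\dot\nu|^2/s\big)\ge c'v^2|\dot\pi|^2,
\]
uniformly as $|\alpha|\to\infty$. In Euclidean coordinates $x$ on a bounded region, we conclude that
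\begin{gather*}
\dot\pi(A_\pi\dot\pi)\ge c(1+|\pi|)|\dot\pi|^2,\qquad |A_\pi|\le C(1+|\pi|),\qquad \pi(A)\ge c|\pi|^3-C,\\
|A_x|+|A_f|\le C(1+|\pi|)^2,\qquad |\mathcal S|\le C(1+|\pi|).
\end{gather*}

These are the natural structure conditions for a divergence form equation with cubic growth. Under them, with the regularity just shown, the Dirichlet problem has a $C^2(\overline\Omega)$ solution, and the stated boundary gradient bound holds \cite[Theorems 10.9, 14.1 and 15.11]{GT}.

Since $A=0$ and $\mathcal S>0$ at $\pi=0$, the solution satisfies a linear uniformly elliptic inequality $a^{ij}f_{ij}+b^if_i>0$ with bounded coefficients. The maximum principle and Hopf's lemma give $f<1$ in $\Omega$ and $df\ne0$ on $\partial\Omega$.

At almost every point of $\{\nabla_bf=0\}$, the derivative of $\nabla_bf$ vanishes, and hence so does $Tf$. Thus $df=0$ almost everywhere on this set, and then the Hessian of $f$ also vanishes almost everywhere on it. By the differential inequality, the set is null.
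\end{proof}

\begin{proof}[Proof of Theorem B]
First let $\Omega$ be any bounded smooth domain, and let $f$ solve \eqref{pde}. We claim that
\begin{equation}\label{flux}
N(N+2)|\Omega|+\int_{\partial\Omega}\beta\,dP\le0 .
\end{equation}

Choose a smooth $f_r$ with $\|f_r-f\|_{C^2}\le r$. Put $f_{r,\zeta}=f_r+\zeta\cdot z$ for $\zeta\in\mathbb R^N$, $|\zeta|\le r$. For this function,
\[
|\Div A-\mathcal S|\le Cr,\qquad |\eta|\le C\big(1+|\nabla_bf_r+\zeta|^{-1}\big).
\]
The mean over $\zeta$ of $\int_\Omega|\eta(\Div A-\mathcal S)|$ is therefore at most
\[
Cr+C\int_\Omega\frac r{r+|\nabla_bf_r|}.
\]
This tends to $0$, since $\{\nabla_bf=0\}$ is null. By Sard's theorem, we can choose $\zeta=\zeta(r)$ so that $\int_\Omega|\eta(\Div A-\mathcal S)|\to0$ and $0$ is a regular value of $\nabla_bf_{r,\zeta}$.

Integrate \eqref{main} over $\{f_{r,\zeta}<1-C'r\}\Subset\Omega$, cutting off where $|\nabla_bf_{r,\zeta}|\le\tau$. That set has volume $O(\tau^N)$, so the cutoff error is $O(\tau^{N-3})$ and disappears as $\tau\to0$. The flux of $\mathcal V$ through a level set is $\int\beta\,dP$. As $r\to0$, the level sets converge to $\partial\Omega$ in $C^2$. Since $|\beta|\,dP\le C|n_\xi|^{-1}dA$, Lemma 2.2 allows passage to the limit. This proves \eqref{flux}.

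Next we bound $\beta$ from below. On the boundary $R=1$, and
\[
\beta=\mu(H-N)+p-h\mu-N-1-\delta .
\]
Suppose $H\ge N-1$, and put $\tau=\varphi\,(H-N)$. For every $M>0$,
\begin{equation}\label{low}
\beta\ge\Phi(\tau)-N-1-\delta-20M_0\sqrt s .
\end{equation}
Indeed:
\begin{itemize}
\item If $M\le\frac12$, then $p\ge1$, $0\le\mu\le\varphi$ and $h\mu\le20M_0\sqrt s$. Also $1+\min(\tau,0)\ge\Phi(\tau)$.
\item If $\frac12\le M\le M_3/2$, then $h\le0$ and $M\tau+4(M-1)^2\ge\Phi(\tau)$.
\item If $M\ge M_3/2$, then $-h\ge1$, so $\mu(H-N-h)\ge\max(\tau,0)\ge\Phi(\tau)$.
\end{itemize}

Now let $\Omega$ be as in Theorem B. Approximate it in $C^2$ by smooth domains, and apply \eqref{flux} to these. By Lemma 4.1, $M$ is uniformly bounded on their boundaries. Their $p$-mean curvatures converge to $H$ locally uniformly on the regular part of $\Sigma$. By Lemma 2.2, a small neighborhood of the singular set contributes uniformly little. Thus \eqref{low} gives
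\[
N(N+2)|\Omega|\le\int_\Sigma\Big(N+1-\Phi\big(\varphi\,(H-N)\big)+\delta+20M_0\sqrt s\Big)dP .
\]
The function $s$ is $dP$-integrable by Lemma 2.2. Letting $\varepsilon,M_0\to0$ and then $\delta\to0$ proves \eqref{HK}.

The second assertion follows because $\Phi\ge0$ on $[0,\infty)$. Equality for Pansu spheres is \eqref{Mink} below.
\end{proof}

\section{Proof of Theorem A and Theorem C}

\begin{proof}[Proof of Theorem A]
The hypersurface $\Sigma$ bounds a bounded domain $\Omega$. Under dilations, $P$ and $|\Omega|$ are homogeneous of degrees $N+1$ and $N+2$. The first variation formula, to which the singular set does not contribute when $n\ge2$ (see \cite[Section 3.1]{CKL1}), gives
\begin{equation}\label{Mink}
(N+1)P(\Sigma)=(N+2)H|\Omega| .
\end{equation}
So $H>0$, and after a dilation $H=N$. Then equality holds in \eqref{HK}.

Deform $\Sigma$ with velocity $\phi\nu$, where $\phi$ is smooth and compactly supported in the regular part. For small times of either sign, \eqref{HK} still holds. So the first variation of the difference of its two sides vanishes:
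\[
0=\int_\Sigma\big(N(N+2)\phi-(N+1)N\phi-wL\phi\big)\,dP=\int_\Sigma\phi\,(N-Lw)\,dP .
\]
Hence $Lw=N$ on the regular part. On the other hand, $L\alpha=0$ and \eqref{w} give
\[
Lw=w''|\nabla\alpha|^2+\frac qs=N+\frac{2md+Q}s+\frac{2|E|^2}{s^2}.
\]

Apply \eqref{B} to the bounded function $G(\alpha)=\int_0^\alpha2mw\,s^{-2}\,d\alpha$. Its right side is $2mwd/s-2wX\cdot E/s^2$. By Lemma 2.2 this has integral zero. Therefore
\[
0=\int_\Sigma w(Lw-N)\,dP=\int_\Sigma w\Big(\frac Qs+\frac{2|E|^2}{s^2}+\frac{2X\cdot E}{s^2}\Big)dP\ge\frac13\int_\Sigma\frac{wQ}s\,dP,
\]
where we used \eqref{CS}. So $Q=0$, which means that $\Sigma$ is umbilic with $k=1$ and $l=2$. A closed, connected, umbilic hypersurface with $l=2k$ is a Pansu sphere up to translation \cite[Theorem 1.3]{CCHY1}.
\end{proof}

\begin{proof}[Proof of Theorem C]
We use Theorem B and Propositions 2.2--2.4 of \cite{CCHY2}. Since $\Sigma$ is closed, $\alpha$ does not vanish identically. So, after a translation, $\Sigma$ is rotationally invariant, with $|z|=r=(\alpha^2+k^2)^{-1/2}$. Its singular points are isolated. On the regular part, $\alpha$ and $k$ are constant on the leaves generated by $\xi'$, these leaves are transversal to $e$, and
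\[
ek=(l-2k)\alpha,\qquad e\alpha=k^2-\alpha^2-kl .
\]
Consequently $er=\alpha r$. Rotational invariance also gives $z=r^2(k\nu+\alpha e)$, so $et=-kr^2$.

We have $\sigma_{i,n}=\binom{2n-2}{i-1}lk^{i-1}+\binom{2n-2}ik^i$. Let $k_0>0$ be the value of $k$ for which $l=2k$ yields the given constant. Then $e(k^i)=(2n+i-1)(k_0^i-k^i)\alpha$. Hence
\[
I=r^{2n+i-1}(k^i-k_0^i)
\]
is constant on the regular part, which is connected. For $i=1$ this is the first integral of \cite{RR1}.

Suppose there is a singular point. Then $r\to0$ there and $|k|\le1/r$, so $I=0$. Thus $l=2k$, and \cite[Theorem 1.3]{CCHY1} applies.

Suppose there is no singular point. At a maximum of $t$ we have $k=0$. For $i\ge2$ this contradicts $\sigma_{i,n}>0$. For $i=1$ it forces $I<0$. Then $\tau(r)=kr=k_0r+Ir^{1-2n}$ is increasing. Along a curve of $e$,
\[
(er)^2=1-\tau^2,\qquad eer=-\tau\tau'(r),
\]
so $r$ oscillates between the values at which $\tau=\pm1$. In each half period, $t$ decreases by
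\[
\int_{-1}^1\frac r{\tau'(r)}\,\frac{\tau\,d\tau}{\sqrt{1-\tau^2}} .
\]
This is positive, because $r/\tau'(r)$ is increasing. So $t$ is unbounded, contrary to the compactness of $\Sigma$.
\end{proof}

\end{document}
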